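\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[ruled,vlined]{algorithm2e}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\ALG}{\mathrm{ALG}}
\newcommand{\E}{\mathbb{E}}
\SetAlgorithmName{Procedure}{Procedure}{List of Procedures}

\title{Logarithmically Many Copies Make Weighted $k$-server\\
Polynomially Competitive on Every Metric}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
The weighted $k$-server problem is far harder than its unweighted counterpart. On uniform metrics, its competitive ratio is doubly exponential in $k$ for deterministic algorithms and exponential for randomized ones. On arbitrary metrics, no competitive algorithm has been published for $k\geq3$. We ask how many copies of each server an online algorithm needs to become polynomially competitive against an adversary with one copy. For deterministic algorithms, we prove that the answer is $\Theta(\log k)$. With $\lceil3\log_2(2k)\rceil$ copies, a polynomial-time algorithm is $O(k\log k)$-competitive on \emph{every} metric space. With $(1-\varepsilon)\ln k$ copies, the ratio is $\exp(k^{\varepsilon-o(1)})$ or more, even on a uniform metric. We also prove that on uniform metrics, \emph{two} copies bring the randomized ratio down to a polynomial in $k$. Thus, the exponential lower bound of Ayyadevara and Chiplunkar does not survive one spare copy of each server.
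\end{abstract}

\section{Introduction}

In the $k$-server problem of Manasse, McGeoch, and Sleator~\cite{MMS}, points of a metric space are requested one at a time. Each must be visited by one of $k$ servers before the next is revealed, and the cost is the total distance traveled. An online algorithm is $c$-\textit{competitive} if its (expected) cost is at most $c$ times the offline optimum, plus a constant that does not depend on the requests. Randomized algorithms are always measured against an \textit{oblivious} adversary, which fixes the requests in advance. Koutsoupias and Papadimitriou~\cite{KP} proved a ratio of $2k-1$ on every metric. Recent preprints establish the optimal deterministic ratio $k$~\cite{CKZ} and the randomized ratio $O(\log^2k)$~\cite{OAI}.

In the weighted $k$-server problem, the servers have weights $w_1\leq\cdots\leq w_k$, and a movement costs its length times the weight of the server. The goal is a ratio that depends on $k$ only. On uniform metrics, Fiat and Ricklin~\cite{FR} gave a deterministic algorithm with a doubly exponential ratio, and Bansal, Eli\'a\v{s}, and Koumoutsos~\cite{BEK} showed that this is unavoidable. Ayyadevara and Chiplunkar~\cite{AC} proved a lower bound of $\Omega(2^k)$ for randomized algorithms. The randomized upper bound was then lowered to $\exp(O(k^2))$ by Bijoy, Mondal, and Chiplunkar~\cite{BMC}, and to $20^k$ by Hwang~\cite{Hwang}. For arbitrary metrics, the published algorithms we know of are restricted to $k\leq2$~\cite{SS}.

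\subsection{Weighted $k$-server with Extra Servers}

The lower bounds rule out a polynomial ratio even on the simplest metrics. The classical response to such a barrier is resource augmentation: Sleator and Tarjan~\cite{ST} showed that doubling the cache reduces the ratio of paging from $k$ to $2$. Call an online algorithm \textit{$m$-fold} if it has $m$ servers for each server of the adversary, all of the same weight as that server. How large must $m$ be for a polynomial ratio?

The value $m=k$ suffices trivially, because one can run an unweighted algorithm on the copies of the lightest server. The only other result we know of is due to Gupta, Kumar, and Panigrahi~\cite{GKP}. For uniform metrics and $\ell$ distinct weights, they gave a randomized $2\ell$-fold algorithm with ratio $O(\ell^2\log\ell)$. Here $\ell$ can be as large as $k$. Our main result is that logarithmically many copies suffice, deterministically and on all metrics.

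\begin{theorem}\label{thm_upper}
Let $m=\lceil3\log_2(2k)\rceil$. There is a deterministic polynomial-time $m$-fold algorithm for weighted $k$-server that is $O(k\log k)$-competitive on every metric space, and one that is $O(\log k)$-competitive on uniform metrics.
\end{theorem}

This number of copies is optimal up to a constant factor.

\begin{theorem}\label{thm_lower}
Fix $0<\varepsilon<1$ and let $m\leq(1-\varepsilon)\ln k$. For suitable weights, every deterministic $m$-fold algorithm has competitive ratio $\exp(\Omega(k^{\varepsilon}/\log^2k))$ on the uniform metric with $mk+1$ points. For constant $m$, the bound is $\exp(\Omega(k))$.
\end{theorem}

On uniform metrics, randomization crosses this threshold with the least possible number of copies.

\begin{theorem}\label{thm_two}
On uniform metrics, there is a randomized $2$-fold algorithm for weighted $k$-server with competitive ratio $O(k^{13})$, and a deterministic one with ratio $\exp(O(k^2\log k))$.
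\end{theorem}

So a second copy removes one level of exponentiation from both the deterministic and the randomized ratio. We have not optimized the exponent $13$. Our methods also improve the bound of~\cite{GKP}: with the same $2\ell$ copies, we get a deterministic ratio of $2\ell$ on uniform metrics, and $4\ell k$ on arbitrary metrics.

\subsection{Comparison with Earlier Techniques}

Our proofs build on earlier ideas as follows.
\begin{enumerate}
\item Gupta et al.~\cite{GKP} let all weight classes approach a request simultaneously, and so do we. From each class we require the guarantee of the frequent-items algorithm of Misra and Gries~\cite{MG}: with $n$ servers, no single server of the adversary accounts for more than a $1/(n+1)$ fraction of the effort. The main step is to achieve this on arbitrary metrics. We run the Double Coverage algorithm of Chrobak and Larmore~\cite{CL} on a tree of optimal single-server paths. The tree is built as in the reduction of layered graph traversal to trees~\cite{FFKRRV}.
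\item Our lower bound uses nested sets of points, as does the integrality gap in~\cite{GKP}. That construction has a cheap fractional solution, whereas we need a cheap integral one. We obtain it by random placement, and its analysis leads to the harmonic sum familiar from cup games~\cite{DS}.
\item Like~\cite{FR,BMC}, our $2$-fold algorithm handles one weight at a time and examines candidate positions for the heavy servers. With one copy, there are doubly exponentially many candidates, and the bound of~\cite{AC} is essentially the logarithm of their number. With two copies, we only need to cover the points where two offline solutions collide. Representative sets~\cite{Monien} leave $k^{O(k)}$ candidates at each step. We choose among them by multiplicative weights with lazy resampling~\cite{BB,GVW}.
\end{enumerate}

\section{Preliminaries}

We allow any server to move in any round. Additive constants may depend on the metric, the weights, and the initial positions, so the initial positions do not matter.

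We prove Theorem~\ref{thm_upper} through a more general problem. In the \textit{$\ell$-type problem}, there are metric spaces $M_1,\ldots,M_{\ell}$. In $M_j$, the adversary has $h_j$ servers and the algorithm has $n_j\geq1$ servers. A request consists of one point from each space, and it is served when at least one of these points is occupied. The cost is the total distance traveled.

\begin{theorem}\label{thm_types}
Suppose that
\[\delta=1-\sum_{j=1}^{\ell}\frac{h_j}{n_j+1}>0\text{.}\]
Then the $\ell$-type problem has a deterministic polynomial-time algorithm with competitive ratio $\sum_jn_j/\delta$. If each $M_j$ is a scaled uniform metric, it has one with ratio $\ell/\delta$.
\end{theorem}

Theorem~\ref{thm_lower} is immediate from the following bound.

\begin{theorem}\label{thm_lower_concrete}
Let $k\geq4e^{m+1}$. For suitable weights, every deterministic $m$-fold algorithm on the uniform metric with $mk+1$ points has competitive ratio at least
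\[\frac13\exp\left(\frac{2(ke^{-m-1}-4)}{m^2}\right)\text{.}\]
\end{theorem}

We use one concentration inequality.

\begin{proposition}[Azuma--Hoeffding]\label{prop_azuma}
Let $Z_1,Z_2,\ldots$ be finitely many martingale differences. Suppose that, given the past, $Z_i$ lies in an interval of length $b_i$. Then $\Pr[\sum_iZ_i\geq a]\leq\exp(-2a^2/\sum_ib_i^2)$ for all $a>0$.
\end{proposition}

We also use \textit{Double Coverage} on a metric tree, in which servers may stand inside edges. Given a target vertex $v$, a server is \textit{active} if no other server lies on its path to $v$. Among servers at the same point, at most one is active. All active servers move towards $v$ at unit speed until one arrives. In particular, the distance from $v$ to the nearest server falls at unit rate. Let $D$ be the tree distance, let $s_1,\ldots,s_n$ be the positions of the servers, and for a point $z$ of the tree define
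\[\Phi(z)=(n+1)\sum_aD(z,s_a)-\sum_{a<b}D(s_a,s_b)\text{.}\]
By the triangle inequality, $\Phi$ is non-negative and $n(n+1)$-Lipschitz in $z$. We verify the following rates in Appendix~\ref{app_dc}.

\begin{lemma}\label{lem_dc}
While Double Coverage runs with target $v$, the value $\Phi(v)$ decreases at rate $2n$, and for every $z$, the value $\Phi(z)$ increases at rate at most $2$. If all servers start at one point and Double Coverage runs for a total time $\theta$, with any sequence of targets, then the servers travel at most $2\theta$ in total.
\end{lemma}

\section{Algorithm and Analysis for Arbitrary Metrics}

Each type is managed by a procedure that can be paid to come to a request. An \textit{$(n,\alpha)$-tracker} for a metric space $(M,d)$ is a deterministic online procedure controlling $n$ servers. In round $t$, it is shown a point $p_t$, announces a \textit{price} $\pi_t\geq0$, and receives a \textit{payment} $y_t\in[0,\pi_t]$. With $Y=\sum_ty_t$, it must satisfy the following properties.
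\begin{enumerate}
\item If $y_t=\pi_t$, then it ends round $t$ with a server at $p_t$.
\item Its servers travel at most $\alpha Y$ in total.
\item For every sequence $x_0,x_1,\ldots$ of points,
\[\sum_{t:\,x_t=p_t}y_t\leq\frac{Y}{n+1}+\sum_td(x_{t-1},x_t)+b(x_0)\text{,}\]
where $b(x_0)$ does not depend on the points shown or on the payments.
\end{enumerate}
Think of $x$ as one server of the adversary, which collects the payment whenever it stands on the point shown. The third property limits what it can collect beyond the distance it travels.

\begin{lemma}\label{lem_tracker}
Every metric space has an $(n,n)$-tracker. Every scaled uniform metric has an $(n,1)$-tracker. Both run in polynomial time.
\end{lemma}

The uniform case is essentially the algorithm of~\cite{MG}, and we give it in Appendix~\ref{app_uniform}. For an arbitrary metric, put all $n$ servers at some point $p_0$. The tracker grows a tree with a vertex $v_t$ for each point $p_t$, and records a number $g_t$ for each round. Initially, the tree is the single vertex $v_0$, and $g_0=0$. Each real server has a virtual twin, which starts at $v_0$ and moves in the tree. The endpoints of an edge of length zero are identified.

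\begin{algorithm}[H]
\caption{\textsf{track}$(p_t)$}
Choose the \textit{parent} $u\in\{0,\ldots,t-1\}$ that maximizes $g_u-d(p_u,p_t)$\;
Attach a new vertex $v_t$ to $v_u$ by an edge of length $d(p_u,p_t)$\;
Announce $\pi_t=(2/n)\min_aD(v_t,s_a)$ and receive $y_t$\;
Run Double Coverage with target $v_t$ for time $ny_t/2$\;
Set $g_t=g_u-d(p_u,p_t)+y_t$\;
\If{$y_t=\pi_t$}{Take a virtual server at $v_t$ and move its real twin to $p_t$\;}
\end{algorithm}

The number $g_t$ is the largest profit, payments minus distance, of a single server that starts at $p_0$ and collects last in round $t$. The parent does not depend on $y_t$, so the tree can be built before the payment is known. The tree may distort $M$ badly, but it preserves the length of a most profitable path. This is all we need.

\begin{proof}[Proof of Lemma~\ref{lem_tracker} for arbitrary metrics]
If $y_t=\pi_t$, the nearest virtual server reaches $v_t$, so the first property holds. By the triangle inequality, $d(p_u,p_t)\leq D(v_u,v_t)$ for all $u$ and $t$. Therefore, no real server travels more than its twin. Double Coverage runs for a total time $nY/2$, so Lemma~\ref{lem_dc} gives the second property with $\alpha=n$.

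For the third property, we first show that
\begin{equation}\label{eqn_gain}
g_t\leq\frac{Y}{n+1}\qquad\text{for all }t\text{.}
\end{equation}
Let $0=u_0<u_1<\cdots<u_q=t$ be the chain of parents leading to $t$. Put $Y'=\sum_{i\geq1}y_{u_i}$ and $R=\sum_{i\geq1}d(p_{u_{i-1}},p_{u_i})$, so that $g_t=Y'-R$. Consider a point $z$ that starts at $v_0$ and moves to $v_{u_i}$ as soon as that vertex is attached. It travels exactly $R$. The value $\Phi(z)$ starts at zero, and attaching vertices does not affect it. The movements of $z$ raise it by at most $n(n+1)R$. By Lemma~\ref{lem_dc}, Double Coverage lowers it by $n^2Y'$ in rounds $u_1,\ldots,u_q$, and raises it by at most $n(Y-Y')$ in the other rounds. Since $\Phi\geq0$,
\[0\leq n(n+1)R-n^2Y'+n(Y-Y')=n\bigl(Y-(n+1)g_t\bigr)\text{,}\]
which is Equation~\ref{eqn_gain}.

Now take any sequence $x$. Let $t_1<\cdots<t_q$ be the rounds with $x_t=p_t$, and let $t_0=0$. By the choice of parents, $g_{t_i}\geq g_{t_{i-1}}-d(p_{t_{i-1}},p_{t_i})+y_{t_i}$. Summing over $i$ and using the triangle inequality, we get
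\[\sum_{i=1}^qy_{t_i}\leq g_{t_q}+d(p_0,x_0)+\sum_td(x_{t-1},x_t)\text{.}\]
Equation~\ref{eqn_gain} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_types}]
Run an $(n_j,\alpha_j)$-tracker in each $M_j$. When a request arrives, show each tracker its point of the request. Let $y_t$ be the least of the announced prices, and pay $y_t$ to every tracker. One tracker is paid in full, so the request is served.

In every round, some server of the optimal solution stands on its point of the request. Summing the third property over all servers of that solution gives
\[Y\leq\sum_j\frac{h_j}{n_j+1}\cdot Y+\OPT+b\]
for a constant $b$. Hence $Y\leq(\OPT+b)/\delta$. The algorithm pays at most $Y\sum_j\alpha_j$, and Lemma~\ref{lem_tracker} gives both ratios.
\end{proof}

Weighted $k$-server with $\ell$ distinct weights is an $\ell$-type problem on scaled copies of one metric. Taking $n_j=2\ell h_j$ gives $\delta>1/2$, and hence the ratios $4\ell k$ and $2\ell$ mentioned in the introduction. To remove the dependence on $\ell$, we let each group of our servers compete with a heavier group of the adversary.

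\begin{proof}[Proof of Theorem~\ref{thm_upper}]
Define a type $j$ for each $j=0,\ldots,\lfloor\log_2k\rfloor$, and let $M_j$ be the given metric scaled by $w_{2^j}$. Assign the adversary's server $i$ to type $j$ if $2^j\leq i<2^{j+1}$. Assign our copies of server $i$ to type $j$ if $2^{j-1}<i\leq2^j$. The adversary's servers of type $j$ have weight at least $w_{2^j}$, and ours have weight at most $w_{2^j}$. So the reduction can only lower the adversary's cost and raise ours.

There are at most $\log_2(2k)$ types, with $h_j\leq2^j$ and $n_j\geq m2^{j-1}$. Therefore,
\[\sum_j\frac{h_j}{n_j+1}<\frac{2\log_2(2k)}{m}\leq\frac23\text{.}\]
Theorem~\ref{thm_types} gives the ratio $3mk$ on arbitrary metrics, and $3\log_2(2k)$ on uniform metrics.
\end{proof}

\section{Adversarial Strategy and Analysis}

Consider the uniform metric on a set $U_k$ of $mk+1$ points, with weights $w_i=\beta^{i-1}$ for a large $\beta$. Fix a deterministic $m$-fold algorithm. The adversary generates each request as follows.

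\begin{algorithm}[H]
\caption{\textsf{adversary}}
\For{$i=k$ down to $1$}{
Choose, by a fixed rule, $m$ points of $U_i$ that include all points of $U_i$ occupied by the algorithm's servers of weight $w_i$\;
Let $U_{i-1}$ be $U_i$ without these points\;
}
Request the only point of $U_0$\;
\end{algorithm}

The rule looks only at $U_i$ and at the servers of weight $w_i$. Thus $|U_i|=mi+1$, and $U_i$ depends only on the algorithm's servers heavier than $w_i$. The requested point is unoccupied, so the algorithm pays at least $1$ in every round.

The adversary serves the requests using a \textit{random placement}. For $i=k,\ldots,1$, let $F_i$ be the set of points of $U_i$ not occupied by its servers $i+1,\ldots,k$. It puts server $i$ on a uniformly random point of $F_i$, or on a fixed point if $F_i$ is empty.

\begin{lemma}\label{lem_miss}
If $k\geq4e^{m+1}$, then the random placement leaves the point of $U_0$ unoccupied with probability at most $\gamma=\exp(-2(ke^{-m-1}-4)/m^2)$.
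\end{lemma}

\begin{proof}
Let $\varphi_i=|F_i|/|U_i|$, so that $\varphi_k=1$. Permuting $U_i$ preserves each of $U_i,\ldots,U_k$. Hence, given $\varphi_k,\ldots,\varphi_i$, the set $F_i$ is a uniformly random subset of $U_i$ of its size. After server $i$ is placed, what remains of $F_i$ is a uniformly random subset of size $\max(|F_i|-1,0)$. The set $F_{i-1}$ is its intersection with $U_{i-1}$. Therefore, the variables
\[Z_i=\varphi_{i-1}-\max\left(\varphi_i-\frac{1}{mi+1},\,0\right)\]
are martingale differences as $i$ decreases. Only $m$ points of $U_i$ lie outside $U_{i-1}$, so given the past, $Z_i$ lies in an interval of length $m/|U_{i-1}|<1/(i-1)$.

Let $h=\lfloor ke^{-m-1}\rfloor-2\geq2$. If the point of $U_0$ is unoccupied, then every $F_i$ is non-empty, and so
\[0<\varphi_h=1-\sum_{i=h+1}^k\frac{1}{mi+1}+\sum_{i=h+1}^kZ_i\text{.}\]
The first sum is at least $\frac1m\ln\frac{k+2}{h+2}\geq1+\frac1m$, so the second exceeds $1/m$. We have $\sum_{i>h}(i-1)^{-2}\leq1/(h-1)$. By Proposition~\ref{prop_azuma}, the probability is at most $\exp(-2(h-1)/m^2)\leq\gamma$.
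\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_lower_concrete}]
The request sequence is deterministic. We describe a random offline solution that, before each request, is distributed as the random placement for the current sets. If the request is unoccupied, the lightest server visits it and returns. By Lemma~\ref{lem_miss}, this costs at most $2\gamma$ in expectation.

Suppose the heaviest server that the algorithm moves in this round has weight $w_j$. Then $U_j,\ldots,U_k$ do not change. So the adversary can restore the distribution by keeping servers $j,\ldots,k$ in place and redrawing the others. This costs at most $\sum_{i<j}w_i\leq w_j/(\beta-1)$.

Take $\beta\geq1+1/\gamma$. In the round, the algorithm pays at least $w_j\geq1$, and the adversary pays at most $3\gamma w_j$ in expectation. Hence $\OPT\leq3\gamma\cdot\ALG+b$, where $b$ is the cost of the first placement. Since $\ALG$ grows without bound, the competitive ratio is at least $1/(3\gamma)$.
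\end{proof}

\section{Two Copies on Uniform Metrics}

We now prove Theorem~\ref{thm_two}. Assume that $k\geq2$ and that there are more than $k$ points, since otherwise the claim is trivial. Set
\[\eta=1/k,\qquad T=6k^5,\qquad B=18k^7,\qquad\Lambda=k^{k+2}\text{.}\]
Round every weight down to a power of $B$. This loses a factor of at most $B$ in the ratio. Let $W_1<\cdots<W_{\ell}$ be the distinct rounded weights. Servers of weight $W_j$ have \textit{level} $j$. The adversary has $h_j$ of them, and we have $2h_j$.

If two offline solutions serve the same sequence, then they collide at every request. So it is enough to cover their collisions. We make the lighter of the two colliding servers responsible for each collision, and use our freedom to replace either solution by one that collides less.

Each level $j\geq2$ cuts time into \textit{segments}. In each segment, it \textit{holds} a fixed set of at most $2h_j$ points, which it covers with its servers. The segments of level $j$ refine those of level $j+1$. Let $s_j$ be their number, and regard the whole sequence as one segment of level $\ell+1$. Let $K^j_t$ be the union of the sets held at time $t$ by the levels above $j$. No level is influenced by the levels below it.

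A \textit{$j$-pair} consists of two solutions to the request sequence, each with the adversary's $k$ servers and arbitrary starting positions, subject to one condition:
\begin{quote}
if, at time $t$, a point is occupied in both solutions by servers of level greater than $j$, then it belongs to $K^j_t$.
\end{quote}
The \textit{$j$-cost} of a pair charges $W_{\min(i,j)}$ for each movement of a server of level $i$. Let $V_j$ be the least $j$-cost of a $j$-pair. Two copies of the optimal solution form an $\ell$-pair, so $V_{\ell}\leq2\,\OPT$. The task of level $j$ is to ensure that $V_{j-1}$ is barely larger than $V_j$.

Fix $j\geq2$ and a segment of level $j+1$, in which $K^j_t$ is a constant set $K$. Call a server \textit{heavy} if its level is at least $j$, and \textit{light} otherwise. Let $\kappa$ be the number of heavy servers in one solution, and call a set $X$ \textit{admissible} if $1\leq|X|\leq\kappa$. For an interval $I$ of requests, let $c_I(X)$ be the least cost at which the light servers of one solution, starting from positions of our choice, can serve the requests of $I$ outside $X$. For a set $S$ of points, define
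\[f_I(S)=\min\bigl\{c_I(X)+c_I(X')\;:\;X,X'\text{ admissible, }X\cap X'\subseteq K\cup S\bigr\}\text{.}\]
This value is zero for a single request and does not increase when $I$ shrinks. It grows by at most $2W_1$ when a request is appended. The next lemma says that a short list of points witnesses every possible improvement of $S$. We prove it in Appendix~\ref{app_list}.

\begin{lemma}\label{lem_list}
For every interval $I$, there is a set $L_I$ of at most $\Lambda$ points, determined by the requests of $I$, such that $f_I(S^*)<f_I(S)$ implies $L_I\cap(S^*\setminus S)\neq\emptyset$.
\end{lemma}

Level $j$ works in \textit{phases}, and in each phase it grows a tree. Let $\tau=W_j/T$. A node has a set $S$ and a \textit{window} $I$. The window ends with the first request at which $f_I(S)\geq\tau$. The node then \textit{closes}; until then it is \textit{open}. The root has depth $0$ and $S=\emptyset$, and its window starts with the phase. When a node of depth less than $T-1$ closes, it gets the following children, whose windows start with the next request:
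\begin{itemize}
\item one child with the same set $S$;
\item if $|S|<2h_j$, one child with the set $S\cup\{p\}$ for each $p\in L_I\setminus S$.
\end{itemize}
The phase is \textit{complete} when no open node remains. It is cut short if the segment of level $j+1$ ends first. In either case, a new phase starts with the next request. The phases and their trees do not depend on the random choices of level $j$.

Let $\rho=(1-\eta)/(1+\eta^2)$ and $\xi=\eta^2/\Lambda$. Give a node $v$ of depth $i$ with set $S$ the weight $\omega(v)=\rho^i\xi^{|S|}$. The children of $v$ have total weight at most $\rho(1+\Lambda\xi)\,\omega(v)=(1-\eta)\,\omega(v)$. Level $j$ follows one open node at a time and holds its set. A segment ends when this node closes or the phase ends.

\begin{algorithm}[H]
\caption{\textsf{phase}$(j)$}
Follow the root\;
\ForEach{node $v$ that closes, with simultaneous closings taken in a fixed order}{
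Replace $v$ by its children among the open nodes\;
\If{we were following $v$ and open nodes remain}{
Follow each child $u$ with probability $\omega(u)/\omega(v)$\;
With the remaining probability, follow an open node drawn in proportion to $\omega$\;
}}
\end{algorithm}

\begin{lemma}\label{lem_segments}
The expected number of segments in a phase, complete or not, is at most $(1+3\eta)T$.
\end{lemma}

\begin{proof}
Let $\Omega$ be the total weight of the open nodes. We claim that each open node $u$ is followed with probability $\omega(u)/\Omega$. Suppose a closing reduces the total to $\Omega'>0$. The last line of the procedure is executed with probability $(\Omega-\Omega')/\Omega$. So each node $u$ that is now open, old or new, is followed with probability
\[\frac{\omega(u)}{\Omega}+\frac{\Omega-\Omega'}{\Omega}\cdot\frac{\omega(u)}{\Omega'}=\frac{\omega(u)}{\Omega'}\text{,}\]
which proves the claim.

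When $v$ closes, we have $\Omega'\leq\Omega-\eta\,\omega(v)$. Thus this closing ends a segment with probability at most $\omega(v)/\Omega\leq\eta^{-1}\ln(\Omega/\Omega')$. Every segment of the phase but the last ends at a closing with $\Omega'>0$. The total weight starts at $1$, and it is at least $\rho^T\xi^{2k}$ as long as it is positive. Also, $\ln(1/\rho)\leq\eta+2\eta^2$ and $1/\xi=k^{k+4}$. Hence the expected number of segments is at most
\[1+(1+2\eta)T+2k^2(k+4)\ln k\leq(1+2\eta)T+6k^4=(1+3\eta)T\text{.}\qedhere\]
\end{proof}

\begin{lemma}\label{lem_phases}
Level $j$ has at most $(1+\eta)V_j/W_j$ complete phases.
\end{lemma}

\begin{proof}
Take an optimal $j$-pair and a complete phase. We show that the pair has $j$-cost at least $(1-\eta/2)W_j\geq W_j/(1+\eta)$ within the phase. This is clear if a heavy server moves. Otherwise, the heavy servers of the two solutions occupy fixed sets $X$ and $X'$. Let $S^*=(X\cap X')\setminus K$. By the definition of a $j$-pair, each point of $S^*$ carries a server of level $j$ in at least one solution. So $|S^*|\leq2h_j$.

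Walk from the root to depth $T-1$, keeping the set $S$ of the current node inside $S^*$. Let $I$ be the window of this node. If $f_I(S^*)\geq\tau$, the pair pays at least $c_I(X)+c_I(X')\geq\tau$ within $I$, and we go to the child with the same set. Otherwise $f_I(S^*)<\tau\leq f_I(S)$. Lemma~\ref{lem_list} then gives a point $p\in L_I\cap(S^*\setminus S)$, and we go to the child with the set $S\cup\{p\}$. The second case occurs at most $|S^*|\leq2k$ times. The $T$ windows on the walk are disjoint, so the pair pays at least $(T-2k)\tau\geq(1-\eta/2)W_j$.
\end{proof}

\begin{lemma}\label{lem_glue}
We have $V_{j-1}\leq(1+\eta)\,s_jW_j/T$.
\end{lemma}

\begin{proof}
Consider a segment $I$ in which level $j$ holds $S$. It lies inside the window of a node with the set $S$, so $f_I(S)\leq\tau+2W_1$. Take sets $X$ and $X'$ attaining $f_I(S)$. Let the heavy servers of two solutions occupy exactly $X$ and $X'$ throughout $I$, and let the light servers serve the other requests optimally. Heavy servers collide only in $K\cup S=K^{j-1}_t$. Joining these solutions over all segments therefore gives a $(j-1)$-pair. Each change of segment has $(j-1)$-cost at most $2kW_{j-1}$. Finally, $2W_1+2kW_{j-1}\leq3kW_j/B=\eta\tau$.
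\end{proof}

Level $1$ serves the requests that lie outside $K^1_t$ by running Least-Recently-Used with its $2h_1$ servers. This completes the description of the algorithm.

\begin{proof}[Proof of Theorem~\ref{thm_two}]
For $j\geq2$, let $a_j=\E[s_j]\,W_j/T$. Each segment of level $j+1$ contains at most one incomplete phase of level $j$. Applying Lemmas~\ref{lem_segments} and~\ref{lem_phases} conditionally on the levels above $j$, we get
\begin{equation}\label{eqn_rec}
a_j\leq(1+3\eta)\bigl((1+\eta)\,\E[V_j]+W_j\,\E[s_{j+1}]\bigr)\text{.}
\end{equation}
For $j=\ell$, this gives $a_{\ell}\leq e^{4\eta}(2\,\OPT+W_{\ell})$. For $j<\ell$, Lemma~\ref{lem_glue} gives $\E[V_j]\leq(1+\eta)a_{j+1}$, and we have $W_j\,\E[s_{j+1}]\leq(T/B)\,a_{j+1}\leq\eta\,a_{j+1}$. Therefore,
\[a_j\leq(1+3\eta)(1+3\eta+\eta^2)\,a_{j+1}\leq e^{6\eta}a_{j+1}\text{.}\]
Since $\ell\leq k$, every $a_j$ is at most $e^6(2\,\OPT+W_{\ell})$.

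Level $j\geq2$ pays at most $2h_jW_j$ per segment. So these levels together pay at most $\sum_j2h_jTa_j=O(k^6)\cdot(\OPT+W_{\ell})$ in expectation.

It remains to consider level $1$. In an optimal $1$-pair, both solutions occupy every request. If the request is outside $K^1_t$, at least one of them does so with a server of level $1$. Thus $2h_1$ servers can serve all such requests with at most $V_1/W_1$ movements. Least-Recently-Used is $2h_1$-competitive~\cite{ST}, so level $1$ pays at most $2kV_1$ plus a constant. Here $\E[V_1]\leq(1+\eta)a_2$ if $\ell\geq2$, and $V_1\leq2\,\OPT$ if $\ell=1$. The ratio is therefore $O(k^6)$ for the rounded weights, and $O(k^6B)=O(k^{13})$ for the original ones.

For the deterministic algorithm, switch to an arbitrary open node whenever the current one closes. A phase then has no more segments than nodes. A node is determined by its depth and by its at most $2h_j$ additions to $S$, each specified by a depth and a position in a list. So a phase has at most $TN_j$ nodes, where $N_j=(1+T\Lambda)^{2h_j}$. Equation~\ref{eqn_rec} holds with $N_j$ in place of $1+3\eta$. The ratio grows by a factor of at most $\prod_jN_j\leq(1+T\Lambda)^{2k}=\exp(O(k^2\log k))$.
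\end{proof}

\section{Concluding Remarks}

Our results also bear on the generalized $k$-server problem, which is the $k$-type problem with one adversarial server of each type. On uniform metrics, algorithms for weighted $k$-server have so far carried over to its weighted version with similar ratios~\cite{BEKN,BMC,Hwang}. Extra servers separate the two problems exponentially. A polynomial deterministic ratio needs $\Theta(\log k)$ copies in the weighted problem, but between $\Omega(k/\log k)$ and $2k$ copies in the generalized one.

\begin{proposition}
Generalized $k$-server has a deterministic $4k^2$-competitive $2k$-fold algorithm on arbitrary metrics. On uniform metrics with $m+1$ points each, every deterministic $m$-fold algorithm has ratio at least $\frac12(1+1/m)^k$.
\end{proposition}

\begin{proof}
The upper bound is Theorem~\ref{thm_types} with $h_j=1$ and $n_j=2k$. For the lower bound, request an unoccupied point in each space, as in the case $m=1$~\cite{KT}. The algorithm pays at least $1$ per round. The adversary keeps each of its servers at an independent uniformly random point. It misses a request with probability $(1+1/m)^{-k}$, and then pays $2$ for a round trip.
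\end{proof}

Several questions remain open. Theorem~\ref{thm_two} is proved only for uniform metrics, and its algorithm does not run in polynomial time. The main question is whether a constant number of copies gives a polynomial randomized ratio on every metric. Next, Theorems~\ref{thm_upper} and~\ref{thm_lower} locate the deterministic threshold only up to a constant factor. Finally, we do not know whether $O(\log k)$ copies give a polylogarithmic ratio on arbitrary metrics. A constant ratio is impossible, because $\Omega(\log\log k)$ is a lower bound even for equal weights and any number of extra servers~\cite{BBCJ}.

\appendix

\section{Analysis of Double Coverage}\label{app_dc}

\begin{proof}[Proof of Lemma~\ref{lem_dc}]
We use the standard rate computations of~\cite{CL}. Split the motion into finitely many pieces in which the active servers do not change and pass neither a vertex nor $z$. Consider a piece with $q$ active servers. For an active server $a$, let $\nu_a$ be the number of servers whose path to $v$ passes through $a$, including $a$ itself. Each server is counted for exactly one active server, so $\sum_a\nu_a=n$. Server $a$ moves away from $\nu_a-1$ servers and towards the other $n-\nu_a$. Hence $C=\sum_{a<b}D(s_a,s_b)$ changes at rate
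\[\sum_{a\text{ active}}(2\nu_a-1-n)=2n-q(n+1)\text{.}\]

The sum $\sum_aD(v,s_a)$ changes at rate $-q$. So $\Phi(v)$ changes at rate $-q(n+1)-(2n-q(n+1))=-2n$.

An active server moves away from $z$ only if it lies on the path from $z$ to $v$, and this path contains at most one active server. Thus $\sum_aD(z,s_a)$ changes at rate at most $2-q$. So $\Phi(z)$ changes at rate at most $(n+1)(2-q)-(2n-q(n+1))=2$.

Finally, the servers travel at total speed $q$, while $C$ starts at zero and stays non-negative. Integrating the rate of $C$ shows that they travel at most $2n\theta/(n+1)\leq2\theta$.
\end{proof}

\section{Tracker Construction for Uniform Metrics}\label{app_uniform}

\begin{proof}[Proof of Lemma~\ref{lem_tracker} for uniform metrics]
Let $w$ be the distance between distinct points. Each server has a counter in $[0,w]$, initially zero, and may have a \textit{target}. Targets are distinct. When a server's counter reaches $w$, the server moves to its target, and it is \textit{ready} until it gets a new target. In round $t$, consider the following continuous process.
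\begin{itemize}
\item If $p_t$ is the target of a ready server, stop.
\item If $p_t$ is the target of a server that is not ready, raise its counter at unit rate.
\item If $p_t$ is not a target and some counter is zero, make $p_t$ the target of that server.
\item Otherwise, lower all $n$ counters at unit rate.
\end{itemize}
The price $\pi_t$ is the time the process needs to stop, and the tracker runs it for time $y_t$. The first property is immediate. Let $Y^+$ and $Y^-$ be the total times spent raising and lowering. A server moves at most once per target, and only after its counter has been raised by at least $w$. So the total movement is at most $Y^+\leq Y$. Counters are non-negative, so $nY^-\leq Y^+$, that is, $Y^-\leq Y/(n+1)$.

For the third property, let $\Psi\in[0,w]$ be $w$ minus the counter of the server whose target is the current point of the sequence $x$. Take $\Psi=w$ if there is no such server. A movement of $x$ raises $\Psi$ by at most its length. In a round with $x_t=p_t$, raising decreases $\Psi$ at unit rate, and lowering does not change it. In any other round, raising does not change $\Psi$, and lowering increases it at rate at most $1$. Hence the raising time in rounds with $x_t=p_t$ is at most $w$, plus the length of $x$, plus the lowering time in the other rounds. Adding the lowering time in rounds with $x_t=p_t$ gives
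\[\sum_{t:\,x_t=p_t}y_t\leq w+\sum_td(x_{t-1},x_t)+Y^-\text{,}\]
as required.
\end{proof}

\section{List Construction}\label{app_list}

\begin{proof}[Proof of Lemma~\ref{lem_list}]
We use the branching construction of representative sets~\cite{Monien}. For a set $Z$ of at most $\kappa$ points, let $X(Z)$ be an admissible set disjoint from $Z$ that minimizes $c_I$. It exists because there are more than $\kappa$ points and $c_I$ takes finitely many values. Build a tree of sets with root $\emptyset$, in which a set $Z$ with $|Z|<\kappa$ has the children $Z\cup\{p\}$ for $p\in X(Z)$. Let $L_I$ be the union of the sets $X(Z)$ over this tree. Then $|L_I|\leq\kappa\sum_{i=0}^{\kappa}\kappa^i\leq\Lambda$.

Suppose $f_I(S^*)<f_I(S)$, and let $X$ and $X'$ attain $f_I(S^*)$. Start from $Z=\emptyset$. As long as $X(Z)$ meets $X'\setminus X$, add a point of the intersection to $Z$. Each step adds a new point of $X'\setminus X$, so the walk stays in the tree and stops. Let $\widehat X=X(Z)\subseteq L_I$ be the final set. Since $X$ is disjoint from $Z$, we have $c_I(\widehat X)\leq c_I(X)$. Since $\widehat X$ avoids $X'\setminus X$, we have $\widehat X\cap X'\subseteq X\cap X'\subseteq K\cup S^*$.

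Now $c_I(\widehat X)+c_I(X')\leq f_I(S^*)<f_I(S)$. By the definition of $f_I(S)$, some point of $\widehat X\cap X'$ lies outside $K\cup S$. This point belongs to $L_I\cap(S^*\setminus S)$.
\end{proof}

\end{document}
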